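\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ep}{\varepsilon}
\newcommand{\De}{\Delta}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\hA}{\widehat{\mathsf{A}}}
\newcommand{\bS}{\mathsf{S}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\erf}{\operatorname{erf}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\av}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
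\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Plancherel measures in total variation]
{Plancherel measures in total variation:\\ sharp ranges for the sine and Airy approximations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much of a Plancherel random partition of $n$ one can observe
before it becomes distinguishable from its local limit. In the bulk, the total
variation distance between a window of $L\to\infty$ sites centered at $x_0$ and
the discrete sine process is asymptotic to
$\erf\bigl(L^2/(32\sqrt{4n-x_0^2})\bigr)$.

At the edge, the distance between the first $k$ rows and the Airy ensemble,
rounded to the lattice, has exact order $\min(1,k^{5/3}n^{-1/3})$. Thus the two
limit theorems of Borodin, Okounkov and Olshanski hold in total variation
precisely for $L=o(n^{1/4})$ and $k=o(n^{1/5})$. We also prove Bornemann's
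expansions for the law and the moments of the longest increasing subsequence,
without the hypotheses under which they were derived.

The proofs use a depoissonization that applies to all bounded observables. It
rests on an inequality for the coefficients of a determinant.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Plancherel measures}
For a partition $\la$ of $n$, let $\dim\la$ be the dimension of the irreducible
representation of the symmetric group that it labels. The Plancherel measure is
$$
M_n(\la)=\frac{(\dim\la)^2}{n!}\,.
$$
Under $M_n$, the row $\la_1$ has the law of the length of a longest increasing
subsequence of a uniform permutation. We record $\la$ by the point configuration
$\sD(\la)=\{\la_i-i\}_{i\ge1}\subset\Z$.

Two limit theorems describe the fine structure of $M_n$. Borodin, Okounkov and
Olshanski \cite{BOO} proved that a fixed number of consecutive sites inside
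$(-2\sqrt n,2\sqrt n)$ are asymptotically distributed as in the discrete sine
process. Near $2\sqrt n$, a fixed number of rows converges to the Airy ensemble.
This is due to Baik, Deift and Johansson \cite{BDJ} for $\la_1$, and to
\cite{O,BOO,J2} in general.

Later work gave rates for particular observables. In the bulk, Bufetov \cite{Bu}
proved quantitative estimates for fixed local patterns and for the decay of
correlations, and Han and Xiong \cite{HX} expanded the mean number of hooks of a
given length to all orders. For the distribution function of $\la_1$, Baik and
Jenkins \cite{BJ} obtained the rate $n^{-1/6}\sqrt{\log n}$, and Forrester and
Mays \cite{FM} conjectured a correction of order $n^{-1/3}$. Bornemann \cite{Bor}
derived a complete expansion, assuming a ``tameness hypothesis'' on the complex
zeros of the poissonized distribution. Recently Xia \cite{X} obtained a
quantitative local approximation of the law of $\la_1$ by the Tracy--Widom
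density, on the way to Chen's log-concavity conjecture for large $n$. That
conjecture was then proved for all $n$ by Li \cite{Li}.

Here we consider all observables at once, and we let the observed part of the
diagram grow with $n$. We find the optimal rate and the exact range of validity of
both limit theorems in total variation. We know of no earlier result of this kind
for $M_n$.

\subsection{Poissonization and equivalence of ensembles}
The poissonized measure is $M^\theta=e^{-\theta}\sum_n\theta^nM_n/n!$. For two
random configurations with laws $P,Q$ and a set $I\subset\Z$, let $d_I(P,Q)$ be
the supremum of $|P(E)-Q(E)|$ over all events $E$ determined by the configuration
in $I$. Our first result compares $M_n$ with $M^n$, the poissonized measure at
$\theta=n$.

\begin{theorem}\label{t1}
\textup{(i)} If $I_n\subset\Z$ are arbitrary sets with $|I_n|=o(\sqrt n)$, then
$d_{I_n}(M_n,M^n)\to0$.

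\textup{(ii)} If $I$ consists of $L$ consecutive integers and its center $x_0$
satisfies $|x_0|\le(2-\delta)\sqrt n$, then $d_I(M_n,M^n)\le C_\delta L/\sqrt n$.

\textup{(iii)} The total variation distance between the laws of
$(\la_1,\dots,\la_k)$ under $M_n$ and under $M^n$ is at most $C(k^2/n)^{1/3}$.
\end{theorem}

\begin{remark}
In (i) one cannot replace $o(\sqrt n)$ by $O(\sqrt n)$, because the window
$[-3\sqrt n,3\sqrt n]$ determines $|\la|$ with probability tending to one.
\end{remark}

\subsection{The bulk of the spectrum}
Let $S_\be$ be the discrete sine process, that is, the determinantal process on
$\Z$ with kernel $\sin(\be(x-y))/(\pi(x-y))$. Write
$\erf(u)=2\pi^{-1/2}\int_0^ue^{-s^2}ds$.

\begin{theorem}\label{t2}
Fix $\delta>0$. Let $I$ consist of $L$ consecutive integers with center $x_0$,
where $|x_0|\le(2-\delta)\sqrt n$, and put $\be=\arccos(x_0/(2\sqrt n))$. Then
$d_I(M_n,S_\be)\le C_\delta L^2/\sqrt n$. If $n$ and $L$ both tend to infinity, at
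any relative speed, then
\begin{equation}\label{e11}
d_I(M_n,S_\be)=(1+o(1))\,\erf\left(\frac{L^2}{32\sqrt{4n-x_0^2}}\right).
\end{equation}
\end{theorem}

In particular the distance tends to $0$ if and only if $L=o(n^{1/4})$, and it
tends to $1$ if and only if $L/n^{1/4}\to\infty$.

\subsection{The edge of the spectrum}
Let $\zeta_1>\zeta_2>\cdots$ be the Airy ensemble \cite{TW}, the determinantal
process on $\R$ with kernel
$$
\A(\xi,\xi')=\int_0^\infty\Ai(\xi+s)\Ai(\xi'+s)\,ds
=\frac{\Ai(\xi)\Ai'(\xi')-\Ai'(\xi)\Ai(\xi')}{\xi-\xi'}\,.
$$
Denote by $d(n,k)$ the total variation distance between the vectors
$$
(\la_i-i)_{i\le k}\qquad\text{and}\qquad
\bigl(\lfloor2\sqrt n+n^{1/6}\zeta_i\rfloor\bigr)_{i\le k}\,,
$$
where $\la$ has law $M_n$.

\begin{theorem}\label{t3}
There are constants $c,C>0$ such that for all large $n$ and all $k\ge1$
$$
c\,\min\bigl(1,k^{5/3}n^{-1/3}\bigr)\le d(n,k)\le C\,k^{5/3}n^{-1/3}.
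$$
Moreover, $d(n,k)\to1$ if $k/n^{1/5}\to\infty$.
\end{theorem}

For one row we can go beyond the leading order. Let $F$ be the distribution
function of $\zeta_1$.

\begin{theorem}\label{t4}
There are Schwartz functions $F_1,F_2,\dots$ such that for every $m$, uniformly in
$l\in\Z$,
\begin{equation}\label{e12}
M_n(\la_1\le l)=F(\xi)+\sum_{j=1}^{m}F_j(\xi)\,n^{-j/3}+O\bigl(n^{-(m+1)/3}\bigr),
\qquad \xi=\frac{l-2\sqrt n}{n^{1/6}}\,.
\end{equation}
Here $F_1=-\frac1{60}\xi^2F'-\frac35F''$. Every moment of
$n^{-1/6}(\la_1-\frac12-2\sqrt n)$ has an asymptotic expansion in powers of
$n^{-1/3}$. In particular, with $F_0=F$,
$$
\E\la_1\sim2\sqrt n+\frac12+\sum_{j\ge0}n^{1/6-j/3}\int\xi\,dF_j(\xi).
$$
\end{theorem}

\begin{remark}
The form of these expansions and the formula for $F_1$ are Bornemann's \cite{Bor}.
He proved \eqref{e12} for bounded $\xi$ under the tameness hypothesis, and the
expansions of the mean and variance under a further hypothesis on the tails.
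Theorem~\ref{t4} needs neither. We do not prove the tameness hypothesis itself.
\end{remark}

\begin{remark}
We do not obtain an analogue of \eqref{e11} at the edge. When $k$ is of order
$n^{1/5}$, Theorem~\ref{t3} gives the order of $d(n,k)$ but not its limit.
\end{remark}

\subsection{Depoissonization}
The measure $M^\theta$ is determinantal, and there are two standard ways back to
$M_n$. Johansson's lemma \cite{J1} requires an observable that is monotone in $n$.
The contour integral method \cite{JS,BOO} requires bounds for complex $\theta$, and
the bounds in \cite{BOO} deteriorate as the number of sites grows. For the event
$\la_1\le l$, Xia \cite{X} gets a suitable bound from Gessel's Toeplitz
determinant. His bound could replace Lemma~\ref{l22} in the proof of
Theorem~\ref{t4}, but it is specific to that event.

We use the contour integral, together with two estimates valid for any bounded
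observable. The first says that a trace class perturbation of a correlation
kernel, even a non-Hermitian one, has a controlled effect in total variation. The
second says that inserting an observable does not destroy the decay of the
characteristic function of $|\la|$. Both follow from the Cauchy--Binet formula.

\subsection{Organization of the paper}
Section~\ref{s2} develops the depoissonization and proves parts (i) and (ii) of
Theorem~\ref{t1}. Section~\ref{s3} proves Theorem~\ref{t2}. Section~\ref{s4} proves
Theorem~\ref{t3} and part (iii) of Theorem~\ref{t1}, and Section~\ref{s5} proves
Theorem~\ref{t4}. The Appendix contains the general inequalities for determinantal
processes. It is independent of the rest.

Throughout, $n$ is large and
$$
r=\sqrt n,\qquad h=r^{-1/3}=n^{-1/6}.
$$
The letters $c,C$ denote positive constants, which may depend on fixed parameters
such as $\delta$ and $m$. The operator, trace and Hilbert--Schmidt norms are
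$\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$. The restriction of a kernel $K$ to
$I\times I$ is $[K]_I$.

\section{Depoissonization in total variation}\label{s2}

\subsection{The Bessel kernel}
For complex $\rho$ write $J_x=J_x(2\rho)$ and
\begin{equation}\label{e21}
\J_\rho(x,y)=\sum_{s\ge1}J_{x+s}J_{y+s}
=\rho\,\frac{J_xJ_{y+1}-J_{x+1}J_y}{x-y}\,,\qquad x,y\in\Z .
\end{equation}
We use the following facts from \cite{BOO}. For $\rho>0$ the kernel $\J_\rho$ is an
orthogonal projection, and under $M^{\rho^2}$ the set $\sD(\la)$ is determinantal
with this kernel. Furthermore,
\begin{equation}\label{e22}
\partial_\rho\J_\rho(x,y)=J_xJ_{y+1}+J_{x+1}J_y\,.
\end{equation}
For complex $\rho$, the complex measure $M^{\rho^2}$ has correlation kernel
$\J_\rho$ by analytic continuation. The vector $v_x(\rho)=(J_x,J_{x+1})^T$ solves
\begin{equation}\label{e23}
v_x'(\rho)=\begin{bmatrix}x/\rho&-2\\2&-(x+1)/\rho\end{bmatrix}v_x(\rho).
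\end{equation}

Put $\be_x=\arccos(x/2r)$ and $\al_x=2r\sin\be_x-x\be_x-\pi/4$, so that
$d\al_x/dx=-\be_x$. Debye's formula \cite[Chapter~8]{W} states that, uniformly for
integers $|x|\le(2-\delta)r$,
\begin{equation}\label{e24}
J_x(2r)=(\pi r\sin\be_x)^{-1/2}\bigl(\cos\al_x+O(1/r)\bigr).
\end{equation}

\begin{lemma}\label{l21}
For $|x|,|y|\le(2-\delta)r$ we have
$$
\J_r(x,y)=\frac{\sin(\al_y-\al_x)}{\pi(x-y)}+O(1/r),
$$
where the fraction means $\be_x/\pi$ if $x=y$.
\end{lemma}

\begin{proof}
For $x\ne y$ insert \eqref{e24} in \eqref{e21}. We have
$\al_{x+1}=\al_x-\be_x+O(1/r)$ and $\be_y=\be_x+O(|x-y|/r)$, and the claim follows
from
$$
\cos\al_x\cos(\al_y-\be)-\cos(\al_x-\be)\cos\al_y=\sin\be\,\sin(\al_y-\al_x).
$$
Since $\sum_sJ_s^2=1$, for $x\ge0$ we have
$\J_r(x,x)=\frac12-\frac12J_0^2-\sum_{s=1}^xJ_s^2$. Here
$J_s^2=(1+\cos2\al_s)/(2\pi r\sin\be_s)+O(r^{-2})$. The increments of $2\al_s$ are
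monotone and stay away from $2\pi\Z$. By the Kusmin--Landau inequality and
summation by parts, the cosines contribute $O(1/r)$. The other terms form a Riemann
sum for $\frac12-\be_x/\pi$. Negative $x$ are treated in the same way.
\end{proof}

\subsection{The contour integral}
An \emph{observable on $I$} is a bounded complex function $G$ of the configuration
in $I$. We write $\av G_n$ and $\av G^\theta$ for its integrals against $M_n$ and
$M^\theta$. Given weights $q_x\in[0,2]$, we call $G$ \emph{$q$-bounded} if
$|G(S)|\le\prod_{x\in S}q_x$ for all $S$, and we set
$$
D_q=\exp\sum_{x\in I}(q_x-1)\,\J_r(x,x).
$$
Weights other than $q\equiv1$ occur only when $I$ is bounded below.

The Appendix deals with finite sets. To apply it to an infinite set, truncate to
$[-N,N]$ and let $N\to\infty$. All bounds are uniform in $N$, and $\sD(\la)$ agrees
with $\Z_{<0}$ outside a finite set, so dominated convergence applies.

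Let $B(\theta)=\av G^\theta$ and $p_n=e^{-n}n^n/n!\asymp1/r$. Fourier inversion in
$|\la|$ gives
\begin{equation}\label{e25}
\av G_n=\frac1{2\pi p_n}\int_{-\pi}^{\pi}\cE(\chi)\,B(ne^{i\chi})\,d\chi,
\qquad \cE(\chi)=e^{n(e^{i\chi}-1-i\chi)}.
\end{equation}
The integrand equals $\av{Ge^{i\chi(|\la|-n)}}^n$. In this section $s=r|\chi|$, so
that $|\cE(\chi)|\le e^{-s^2/5}$.

\begin{lemma}\label{l22}
If $|I\cap[-r,r]|\le r/4$ and $G$ is a $q$-bounded observable on $I$, then
$$
|\cE(\chi)B(ne^{i\chi})|\le D_q\,e^{-c\min(s^2,s)},\qquad|\chi|\le\pi .
$$
\end{lemma}

\begin{proof}
For large $N$, the size $|\la|$ differs from the sum of the points of
$\sD(\la)\cap[-N,N]$ by a number depending only on $N$. By Proposition~\ref{pA4}
it therefore suffices to show that
$$
\Sigma=\sum_{x,y\notin I}|e^{i\chi x}-e^{i\chi y}|^2\,\J_r(x,y)^2\ge c\min(s^2,s).
$$
Call a pair $\{2j,2j+1\}\subset[-r,r]$ good if it misses $I$. There are at least
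$r/2$ good pairs. By \eqref{e21} and Lemma~\ref{l21}, each pair satisfies
$|\det(v_{2j},v_{2j+1})|\ge c/r$, where $v_x=v_x(r)$.

Group the pairs into at most $3r/\ell$ blocks of at most $\ell$ consecutive pairs,
where $\ell=\max(1,\lfloor\min(r,1/|\chi|)\rfloor)$. Within a block
$|\chi(x-y)|\le\pi$, so the summand of $\Sigma$ is at least
$cs^2\det(v_x,v_y)^2$. Suppose a block contains $m$ good pairs. Summing over their
sites,
$$
\sum_{x,y}\det(v_x,v_y)^2=2\det\Bigl(\sum_xv_xv_x^T\Bigr)\ge c\,m^2/r^2,
$$
because $\sqrt{\det}$ is superadditive on nonnegative $2\times2$ matrices. By
Cauchy--Schwarz, the sum of $m^2$ over the blocks is at least $cr\ell$. Hence
$\Sigma\ge cs^2\ell/r\ge c\min(s^2,s)$.
\end{proof}

\subsection{Half-lines}
For $1\le t\le h^{-2}$ put
$$
I_t=\Z\cap[2r-t/h,\infty),\qquad \eta=h/t,\qquad w=h\sqrt t=(r\eta)^{-1/2}.
$$
Then $\eta\le w\le1$ and $r\eta^3\le1$. Let $\varphi=u+i\eta$ with $|u|\le\pi$, and
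let $\rho=r+\zeta$ with $|\zeta|\le1/w$. We have
\begin{equation}\label{e26}
\bigl|e^{2ir\varphi-2i\rho\sin\varphi}\bigr|
\le\exp\bigl(2r(\cos u\sinh\eta-\eta)+2|\zeta\sin\varphi|\bigr)
\le Ce^{-cu^2/w^2}.
\end{equation}
Since $J_x(2\rho)=\frac1{2\pi}\int_{-\pi}^\pi e^{ix\varphi-2i\rho\sin\varphi}du$,
Parseval's identity and then \eqref{e22} give
\begin{equation}\label{e27}
\sum_{x\in\Z}e^{2\eta(x-2r)}|J_x(2\rho)|^2\le Cw,\qquad
\bigl\|[\J_\rho-\J_r]_{I_t}\bigr\|_1\le Cw|\zeta|.
\end{equation}

As in \cite{JS}, let $b_j(n)$ be the coefficient of $u^j$ in $e^{-nu}(1+u)^n$. It is
a polynomial in $n$ of degree at most $j/2$, and $b_0=1$, $b_1=0$, $b_2=-n/2$.

\begin{proposition}\label{p23}
For every $m$ and every $q$-bounded observable $G$ on $I_t$,
$$
\av G_n=\sum_{j<m}b_j(n)B^{(j)}(n)+O\bigl(D_q\,(h\sqrt t)^m\bigr).
$$
In particular, $|\av G_n-\av G^n|\le CD_q\,h^2t$.
\end{proposition}

\begin{proof}
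If $|\theta-n|\le r/w$ then $|\sqrt\theta-r|\le1/w$. By \eqref{e27} and
Proposition~\ref{pA2}, $|B(\theta)|\le CD_q$ on this disc.

Let $B_m$ be the Taylor polynomial of $B$ at $n$ of degree $m-1$. The right side of
\eqref{e25} is $n!$ times the coefficient of $\theta^n$ in $e^\theta B(\theta)$, so
replacing $B$ by $B_m$ produces the sum in the statement. For $s\le1/(2w)$,
Cauchy's estimates give $|B-B_m|\le CD_q(sw)^m$ at $\theta=ne^{i\chi}$. We integrate
this against $e^{-s^2/5}ds$. For $s>1/(2w)$ we bound $\cE B$ by Lemma~\ref{l22} and
use $|B_m|\le CD_q(sw)^m$. This range contributes $O(D_qe^{-c/w})$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}, parts (i) and (ii)}
Let $G$ be an observable on $I$ with $|G|\le1$. By \eqref{e25},
\begin{equation}\label{e28}
|\av G_n-\av G^n|\le Cr\int_{-\pi}^\pi|\cE(\chi)|\,|B(ne^{i\chi})-B(n)|\,d\chi .
\end{equation}
Write $re^{i\chi/2}=r+\zeta$, so that $|\zeta|\le s/2$, and put
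$\De=[\J_{r+\zeta}-\J_r]_I$.

(i) By Lemma~\ref{l22} and dominated convergence in the variable $s$, it suffices to
show that $B(ne^{i\chi})-B(n)\to0$ for fixed $s$, uniformly in $G$. By
Proposition~\ref{pA2} and \eqref{e22}, this holds if
$\sum_{x\in I_n}|v_x(r+\zeta)|^2\to0$ uniformly for bounded $\zeta$. The sites with
$|x|\le(2-\delta)r$ contribute $O_\delta(|I_n|/r)$, by \eqref{e23} and \eqref{e24}.
The other sites contribute $O(\sqrt\delta)$, by \eqref{e27} with $t=\delta h^{-2}$
and the relation $|J_{-x}|=|J_x|$. Now let $\delta\to0$.

(ii) We may assume that $\ep=L/r$ is smaller than a suitable constant depending on
$\delta$. By Lemma~\ref{l22}, the range $|\chi|>1$ contributes $O(e^{-cr})$ to
\eqref{e28}. So let $|\chi|\le1$.

The propagator of \eqref{e23} from $r$ to $r+\zeta$ is analytic in $x$ on the disc
$|x-x_0|\le r$, and is bounded there by $e^{C|\zeta|}$. Approximate it by its Taylor
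polynomial in $x-x_0$ of degree $p-1$, and recall that $|v_x(r)|^2\le C/r$ on $I$.
We find that the two vectors $(J_x(2r+2\zeta))_{x\in I}$ and
$(J_{x+1}(2r+2\zeta))_{x\in I}$ have norm at most $C\sqrt\ep\,e^{C|\zeta|}$, and lie
within distance $C\ep^{p+1/2}e^{C|\zeta|}$ of the span of the $2p$ vectors
$$
\bigl((x-x_0)^jJ_x(2r)\bigr)_{x\in I},\qquad
\bigl((x-x_0)^jJ_{x+1}(2r)\bigr)_{x\in I},\qquad 0\le j<p .
$$
Let $\Pi$ be the orthogonal projection onto this span. Integrating \eqref{e22} gives
$$
\|\Pi\De\|_1\le\ep\Lambda,\qquad\|(1-\Pi)\De\|_1\le\ep^{p+1}\Lambda,\qquad
\Lambda=Ce^{Cs},
$$
with $C$ independent of $p$. Take $p=\lceil\log\Lambda/\log(1/\ep)\rceil$. By
Corollary~\ref{cA3},
$$
|B(ne^{i\chi})-B(n)|\le C\ep\Lambda^{2p}
\le C\ep\exp\Bigl(Cs+\frac{Cs^2}{\log(1/\ep)}\Bigr).
$$
For small $\ep$, the integral of this against $e^{-s^2/5}ds$ is $O(\ep)$. \qed

\section{Total variation in the bulk of the spectrum}\label{s3}

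\subsection{Tilting the sine process}
We shall identify the law of a Plancherel window, up to a negligible error, with a
marginal of the sine process reweighted by the exponential of a linear statistic.
For a smooth real function $\Phi$ put
$$
\bS_\Phi(x,y)=\frac{\sin(\Phi(x)-\Phi(y))}{\pi(x-y)}\,,\qquad
\bS_\Phi(x,x)=\frac{\Phi'(x)}\pi\,.
$$
Let $\ell=L/2$. For real $f\in C_c^\infty(-2,2)$ let
$\tilde f(s)=\frac1\pi\,\mathrm{p.v.}\!\int f(s')(s-s')^{-1}ds'$ be its Hilbert
transform. We abbreviate $f_x=f((x-x_0)/\ell)$ and
$\tilde f_x=\tilde f((x-x_0)/\ell)$.

Let $X_f$ be the sum of $f_x$ over the points of the configuration, minus the mean of
this sum under $S_\be$. In this section $\E$ refers to $S_\be$. Define
$$
Z_\tau=\frac{e^{\tau X_f}}{\E e^{\tau X_f}}\,,\qquad
\Phi_\tau(x)=\be(x-x_0)+\frac\tau2\,\tilde f_x\,,\qquad
W=\Z\cap[x_0-2\ell,x_0+2\ell].
$$

\begin{proposition}\label{p31}
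Fix $f$ and $T$. For $|\tau|\le T$ and large $\ell$, the restriction of the measure
$Z_\tau\cdot S_\be$ to $W$ is determinantal with a Hermitian kernel
$0\le K_\tau\le1$ such that
$$
\bigl\|K_\tau-[\bS_{\Phi_\tau}]_W\bigr\|_1\le C|\tau|\,\ell^{-2}.
$$
\end{proposition}

\begin{proof}
The sine kernel on the finite set $W$ has spectrum in $(0,1)$, so it equals
$R(1+R)^{-1}$ with $R>0$. The probability of a configuration is proportional to the
corresponding principal minor of $R$, and tilting replaces $R$ by
$e^{\tau f/2}Re^{\tau f/2}$. Differentiating, we get
\begin{equation}\label{e31}
\partial_\tau K_\tau=\tfrac12(fK_\tau+K_\tau f)-K_\tau fK_\tau\,.
\end{equation}
We show that $\bS=\bS_{\Phi}$, with $\Phi=\Phi_\tau$, solves \eqref{e31} up to an
entrywise error $O(\ell^{-N})$ for every $N$.

First, the sum $\sum_z\bS(x,z)f_z\bS(z,y)$ may be replaced by an integral. Indeed,
$$
\bS(x,z)=\frac{\Phi(x)-\Phi(z)}{2\pi(x-z)}\int_{-1}^1e^{i\sigma(\Phi(x)-\Phi(z))}d\sigma ,
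$$
and the $j$th $z$-derivative of the prefactor is $O(\ell^{-j})$. Since
$c\le\Phi'\le\pi-c$, the phases of the nonzero modes in the Poisson summation formula
are nonstationary. These modes contribute $O(\ell^{-N})$.

For $x\ne y$, partial fractions turn the integral into
$$
\mathrm{p.v.}\!\int f_z\,
\frac{\cos(\Phi(x)+\Phi(y)-2\Phi(z))-\cos(\Phi(x)-\Phi(y))}{2\pi^2(x-y)}
\Bigl(\frac1{x-z}-\frac1{y-z}\Bigr)dz .
$$
By nonstationary phase again, the Fourier transform of $f_ze^{-2i\Phi(z)}$ at
frequency $\xi\ge0$ is $O(\ell^{-N}(1+\xi)^{-N})$. So the Hilbert transform of this
function is $if_ze^{-2i\Phi(z)}$, up to an error whose derivative is $O(\ell^{-N})$.
The integral therefore equals
$$
\frac{f_x+f_y}2\,\bS(x,y)
-\cos(\Phi(x)-\Phi(y))\,\frac{\tilde f_x-\tilde f_y}{2\pi(x-y)}+O(\ell^{-N}).
$$
This extends to $x=y$ by continuity. The middle term is $-\partial_\tau\bS(x,y)$,
which proves the claim.

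We have $\|K_\tau\|\le1$, and $\|[\bS]_W\|\le C$ by Hilbert's inequality. The two
kernels agree at $\tau=0$. Gronwall's lemma now bounds the operator norm of their
difference by $C|\tau|\ell^{1-N}$, and $|W|=O(\ell)$.
\end{proof}

Introduce the form
$$
\sigma(f,g)=\frac1{2\pi}\int f\,\tilde g'\,ds
=\frac1{4\pi^2}\int|\xi|\,\hat f(\xi)\,\overline{\hat g(\xi)}\,d\xi .
$$
The derivative of $\log\E e^{\tau X_f}$ is $\sum_xf_x(K_\tau(x,x)-\be/\pi)$. So
Proposition~\ref{p31} gives
\begin{equation}\label{e32}
\log\E e^{\tau X_f}\to\tfrac12\tau^2\sigma(f,f),\qquad\ell\to\infty .
\end{equation}
This is the familiar Szeg\H o-type central limit theorem, see \cite{So}. Applied to
linear combinations, it shows that $(X_f,X_g)$ converges to a Gaussian vector with
covariance $\sigma$, together with all exponential moments.

\subsection{Proof of Theorem \ref{t2}}
Put $\kappa=(4n-x_0^2)^{-1/2}$ and $\tau=\kappa\ell^2\asymp L^2/r$. The right side of
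\eqref{e11} is $(1+o(1))\erf(\tau/8)$.

Assume first that $\tau\le T$ for a fixed $T$, and let
$\Phi(x)=\be(x-x_0)-\kappa(x-x_0)^2/2$. On $I$ we have
$\be_x=\Phi'(x)+O(L^2/r^2)=\Phi'(x)+O(1/r)$. By Lemma~\ref{l21}, the entries of
$[\J_r-\bS_\Phi]_I$ are $O(1/r)$. Hence
\begin{equation}\label{e33}
\|[\J_r-\bS_\Phi]_I\|_1\le\sqrt L\,\|[\J_r-\bS_\Phi]_I\|_2\le CL^{3/2}/r .
\end{equation}
If $L$ is bounded, $\bS_\Phi$ differs from the sine kernel by $O(1/r)$ on $I$, and
Theorem~\ref{t1}(ii) gives $d_I(M_n,S_\be)=O(1/r)$. So let $L$ be large.

For $a>0$ let $f^a(s)=-s\sqrt{a^2-s^2}$ on $[-a,a]$ and $f^a=0$ elsewhere. The
classical formula for the Hilbert transform of the Chebyshev weight gives
$\widetilde{f^a}(s)=a^2/2-s^2$ on $[-a,a]$. Thus
$$
\sigma(f^1,f^1)=\frac1\pi\int_{-1}^1s^2\sqrt{1-s^2}\,ds=\frac18\,.
$$
Fix a small $\ep>0$. Let $g$ and $f$ be the convolutions of $f^{1+\ep}$ and
$f^{1-2\ep}$ with an even mollifier supported in $[-\ep,\ep]$. Then
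$\tilde g(s)=\mathrm{const}-s^2$ on $[-1,1]$, and $f$ is supported in $(-1,1)$. Since
$\widehat{f^1}(\xi)=O(|\xi|^{-3/2})$, the numbers $\sigma(f,f)$, $\sigma(f,g)$ and
$\sigma(g,g)$ all tend to $1/8$ as $\ep\to0$.

Apply Proposition~\ref{p31} to $g$, and let $Z_\tau$ be the corresponding density. On
$I$ the phase $\Phi_\tau$ equals $\Phi$ up to a constant. By \eqref{e33},
Proposition~\ref{pA2} and Theorem~\ref{t1}(ii),
\begin{equation}\label{e34}
d_I(M_n,Z_\tau\cdot S_\be)\le C\tau L^{-1/2}.
\end{equation}
The event $E=\{X_f>\tau\sigma(f,g)/2\}$ is determined by the configuration in $I$, so
\begin{equation}\label{e35}
\E\bigl[(Z_\tau-1)1_E\bigr]\le d_I(Z_\tau\cdot S_\be,S_\be)\le\tfrac12\,\E|Z_\tau-1| .
\end{equation}
By \eqref{e32}, the variables $(Z_\tau-1)/\tau$ are bounded in $L^2$ for
$0<\tau\le T$. With \eqref{e34} this proves $d_I(M_n,S_\be)\le C\tau$ for
$\tau\le T$. For larger $\tau$ that bound is trivial.

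Now let $L\to\infty$, and pass to a subsequence along which $\tau$ converges in
$[0,T]$. Divide \eqref{e35} by $\tau$. By uniform integrability, both outer terms
converge to the corresponding Gaussian expectations. So, up to factors $1+o(1)$, the
lower and upper bounds in \eqref{e35} are
$$
\erf\left(\frac{\tau\,\sigma(f,g)}{\sqrt{8\sigma(f,f)}}\right)
\qquad\text{and}\qquad
\erf\left(\tau\sqrt{\frac{\sigma(g,g)}8}\,\right).
$$
The error \eqref{e34} is $o(\tau)$. Letting $\ep\to0$ gives \eqref{e11} for bounded
$\tau$.

Finally, suppose $\tau\to\infty$. The distance $d_I$ increases with $I$. Passing to
concentric subintervals whose parameter tends to $T$, we get
$\liminf d_I\ge\erf(T/8)$ for every $T$. Hence $d_I\to1$. \qed

\section{Total variation at the edge of the spectrum}\label{s4}

\subsection{Strategy of proof}
Write $X=x+\frac12-2r$ and $Y=y+\frac12-2r$ for $x,y\in\Z$. The point $\zeta_i$ is
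rounded to $x$ exactly when it lies in the cell $Q_x$ of length $h$ with midpoint
$hX$. In this section $\E$ refers to the rounded Airy ensemble, which may have
multiple points.

Let $a_\xi=\Ai(\xi+\cdot)\in L^2(0,\infty)$ and
$$
B_x=\int_{Q_x}a_\xi\otimes a_\xi\,d\xi,\qquad B'_x=h\,a_{hX}\otimes a_{hX},\qquad
\hA(x,y)=h\,\A(hX,hY).
$$
Then $B_x\ge0$ and $\sum B_x\le1$, because the Airy kernel is a projection. In the
notation of the Appendix, the rounded ensemble has generating function $P_B$, and
$P_{B'}=P_{\hA}$. The last function need not define a positive measure. We compare it
with both $M^n$ and the rounded ensemble on the half-lines $I_t$, and then pass from
half-lines to rows.

\subsection{Comparison of kernels}
Recall that $\eta=h/t$ and $w=h\sqrt t$, and note that $rw^5=h^2t^{5/2}$.

\begin{proposition}\label{p41}
For $1\le t\le h^{-2}$ we have, on $\ell^2(\Z)$,
$$
\bigl\|e^{\eta X}(\J_r-\hA)e^{\eta X}\bigr\|_1\le Ch^2t^{5/2},\qquad
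\bigl\|e^{\eta X}\hA\,e^{\eta X}\bigr\|\le C .
$$
Moreover, $\sum_{x\in I_t}\|B_x-B'_x\|_1\le Ch^2t^{5/2}$.
\end{proposition}

\begin{proof}
Let $\varphi=u+i\eta$, $\psi=v-i\eta$, $\Theta_1(\varphi)=2r(\varphi-\sin\varphi)$ and
$\Theta_0(\varphi)=r\varphi^3/3$. For a function $a$ on $\R$ define the sequence
$T_sa(x)=\frac1{2\pi}\int a(u)e^{i(X+s)u}du$. Bessel's inequality on unit intervals
gives
\begin{equation}\label{e41}
\|T_sa\|_{\ell^2}\le\sum_{j\in\Z}\|a\|_{L^2(j,j+1)} .
\end{equation}
Put $a_1(u)=e^{i\Theta_1(\varphi)}1_{|u|\le\pi}$ and $a_0(u)=e^{i\Theta_0(\varphi)}$.
Both are bounded by $Ce^{-cu^2/w^2}$, see \eqref{e26}. The Fourier integrals for $J_x$
and $\Ai$ yield
\begin{align*}
e^{\eta X}\J_r\,e^{\eta X}&=\sum_{s=\frac12,\frac32,\dots}e^{-2\eta s}\,
T_sa_1\otimes\overline{T_sa_1}\,,\\
e^{\eta X}\hA\,e^{\eta X}&=\int_0^\infty e^{-2\eta s}\,T_sa_0\otimes\overline{T_sa_0}\;ds .
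\end{align*}
By \eqref{e41}, cutting $a_0$ and $a_1$ down to $|u|\le1$ changes these operators in
trace norm by at most $C\eta^{-1}e^{-c/w^2}=Crw^2e^{-c/w^2}\le Crw^5$.

After summing or integrating over $s$, the truncated kernels take the form
$$
\mathcal K[\Theta,k]=\frac1{4\pi^2}\int_{-1}^1\int_{-1}^1
e^{iXu-iYv}\,e^{i\Theta(\varphi)-i\Theta(\psi)}\,k(\varphi,\psi)\,du\,dv .
$$
For $\J_r$ we have $\Theta=\Theta_1$ and $k=k_1=i/(2\sin\frac{\varphi-\psi}2)$. For
$\hA$ we have $\Theta=\Theta_0$ and $k=k_0=i/(\varphi-\psi)$. Let
$\Xi=\Theta_1-\Theta_0$ and $\Theta_\sigma=\Theta_0+\sigma\Xi$. The difference of the
truncated kernels is
$$
\mathcal K[\Theta_1,k_1-k_0]
-\int_0^1\mathcal K\Bigl[\Theta_\sigma,\frac{\Xi(\varphi)-\Xi(\psi)}{\varphi-\psi}\Bigr]d\sigma .
$$
The function $k_1-k_0$ is a power series in $\varphi,\psi$ without constant term. The
difference quotient is $r$ times a fixed power series whose terms have degree at least
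$4$. Both series converge absolutely at $|\varphi|=|\psi|=2$.

A monomial $\varphi^i\psi^j$ contributes an operator of rank one. We have
$|e^{i\Theta_\sigma(\varphi)}|\le Ce^{-cu^2/w^2}$ and $|\varphi|\le|u|+w\le2$. So by
\eqref{e41} the trace norm of this operator is at most $C2^{i+j}w^{1+\min(i+j,4)}$. The
total is $O(w^2+rw^5)=O(h^2t^{5/2})$, which is the first claim.

Without truncation, $e^{\eta X}\hA e^{\eta X}$ equals $T\mathcal CT^*$, where
$T\phi=T_0(a_0\phi)$ and $\mathcal C$ is convolution with $i/(u+2i\eta)$ on $L^2(\R)$.
We have $\|\mathcal C\|\le2\pi$, and $\|T\|\le C$ by \eqref{e41}. This is the second
claim.

Finally, the midpoint rule gives
$\|B_x-B'_x\|_1\le Ch^2\int_{Q_x}(\|a_\xi\|\|a''_\xi\|+\|a'_\xi\|^2)\,d\xi$. The number
$\|a_\xi^{(j)}\|^2=\int_\xi^\infty(\Ai^{(j)})^2$ is $O((1+|\xi|)^{j+1/2})$ for
$\xi\le0$, and decays exponentially for $\xi>0$. Summing over $x\in I_t$ gives the last
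claim.
\end{proof}

Let $N_t$ be the number of points in $I_t$. Since
$\int_{-t}^\infty\A(\xi,\xi)\,d\xi\asymp t^{3/2}$, Proposition~\ref{p41} shows that for
some $c_0>0$
\begin{equation}\label{e42}
\av{N_t}^n\asymp\E N_t\asymp t^{3/2},\qquad1\le t\le c_0h^{-2}.
\end{equation}
Now apply Proposition~\ref{pA2} twice, at $[\J_r]_{I_t}$ and at $B$. As long as
$h^2t^{5/2}$ is bounded, every $q$-bounded observable $G$ on $I_t$ satisfies
\begin{equation}\label{e43}
|\av G^n-\E G|\le Ch^2t^{5/2}\bigl(D_q+D_q(B)\bigr).
\end{equation}

\subsection{The upper bounds}
We prove Theorem~\ref{t1}(iii) and the upper bound in Theorem~\ref{t3} together. Put
$t_*=c_0h^{-2}$ in the first case and $t_*=h^{-4/5}$ in the second. Let
$t_j=2^jC_0k^{2/3}$, where $C_0$ is a large constant. If $t_0>t_*$, the claimed bound
is trivial. Otherwise let $t_p$ be the last $t_j$ not exceeding $t_*$.

Let $G$ be a function of the $k$ largest points, with $|G|\le1$. Decompose
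$$
G=G\,1_{N_{t_0}\ge k}+\sum_{j=1}^pG\,1_{N_{t_{j-1}}<k\le N_{t_j}}+G\,1_{N_{t_p}<k}\,.
$$
The first term is an observable on $I_{t_0}$. The $j$th term of the sum is an
observable on $I_{t_j}$. It is $2^k$ times a $q$-bounded one, with $q=\frac12$ on
$I_{t_{j-1}}$ and $q=1$ elsewhere. If $C_0$ is large, \eqref{e42} gives
$2^k(D_q+D_q(B))\le Ce^{-ct_j^{3/2}}$ for these weights.

The last term is at most $2^{k-N_{t_p}}$ in modulus. By Propositions~\ref{pA2} and
\ref{p23}, its expectation under each of the three laws is
$O(e^{-ct_p^{3/2}})=O(h^2)$.

Applying Proposition~\ref{p23} to the other terms, we obtain
$$
|\av G_n-\av G^n|\le Ch^2\Bigl(t_0+\sum_{j\ge1}t_je^{-ct_j^{3/2}}\Bigr)\le Ch^2k^{2/3}.
$$
This is Theorem~\ref{t1}(iii). In the same way, \eqref{e43} gives
$|\av G^n-\E G|\le Ch^2k^{5/3}$. Together these prove $d(n,k)\le Ch^2k^{5/3}$. \qed

\subsection{The lower bound}
We distinguish the two laws by a linear statistic. Let $M$ be a large constant. Choose
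a smooth function $f_0$ supported in $(-M-1,1)$ such that $0\le f_0(s)\le e^{4s}$, with
equality on $[-M,0]$. Let $U$ be the sum of $f(x)=f_0(hX/t)$ over the points of the
configuration. It is an observable on $I_{(M+2)t}$, apart from being unbounded.

Put $\tau=h^2t^{5/2}$. We assume that $t\ge t_1$ for a large constant $t_1$, and that
$\tau\le T$ for some fixed $T$. The constants below do not depend on $T$ once $n$ is
large.

\begin{lemma}\label{l42}
For suitable $M$ and $t_1$ the following hold.

\textup{(a)} The mean shift $\mu=\av U^n-\E U$ is at least $c\tau$.

\textup{(b)} The variance of $U$ under the rounded Airy ensemble is at most $C$.

\textup{(c)} For complex $s$ in a fixed disc about $0$, the function
$\Gamma(s)=\log\av{e^{isU}}^n-\log\E e^{isU}$ is analytic and $|\Gamma(s)|\le C\tau$.
\end{lemma}

\begin{proof}
(a) Let $y=4/t$. By Parseval's identity,
$\sum_xe^{\omega x}J_x(2r)^2=\mathrm I_0(4r\sinh\frac\omega2)$, where $\mathrm I_0$ is
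the modified Bessel function. Using \eqref{e21} and
$\mathrm I_0(z)=e^z(2\pi z)^{-1/2}(1+\frac1{8z}+O(z^{-2}))$, we get
\begin{align*}
\sum_xe^{hyX}\J_r(x,x)
&=\frac{e^{-2rhy}\,\mathrm I_0(4r\sinh\frac{hy}2)}{2\sinh\frac{hy}2}\\
&=\frac{e^{y^3/12}}{2\sqrt\pi\,y^{3/2}}
\Bigl(1+\frac{h^2}{16y}+O\bigl(h^2y^2+h^4y^{-2}\bigr)\Bigr).
\end{align*}
The prefactor is exactly $\int e^{y\xi}\A(\xi,\xi)\,d\xi$, see for example \cite{O}.
The first two derivatives of $\A(\xi,\xi)$ are $-\Ai^2$ and $-2\Ai\Ai'$, which are
bounded. So the midpoint rule shows that this integral equals
$\sum_xe^{hyX}\hA(x,x)+O(h^2t)$. With $\De=\J_r-\hA$ and $t_1$ large, it follows that
$$
\sum_xe^{4\eta X}\De(x,x)\ge c_1\tau
$$
for an absolute constant $c_1>0$. By Proposition~\ref{p41}, applied at $t$ and at $1$,
replacing $e^{4\eta X}$ by $f(x)$ changes the sum by at most
$$
e^{-2M}\sum_xe^{2\eta X}|\De(x,x)|+\sum_xe^{2hX}|\De(x,x)|\le Ce^{-2M}\tau+Ch^2 .
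$$
Fix $M$ so that $Ce^{-2M}<c_1/2$. By the midpoint rule again,
$\sum_xf(x)|\hA(x,x)-\tr B_x|=O(h^2t)$. Increasing $t_1$ gives (a).

(b) We have $\Ai(\xi)^2\le C|\xi|^{-1/2}$ and $\Ai'(\xi)^2\le C(1+|\xi|^{1/2})$. Hence
\begin{align*}
\Var\sum_if_0(\zeta_i/t)
&=\frac12\iint\bigl(f_0(\xi/t)-f_0(\xi'/t)\bigr)^2\A(\xi,\xi')^2\,d\xi\,d\xi'\\
&\le C\iint\Bigl(\frac{f_0(s)-f_0(s')}{s-s'}\Bigr)^2\,
\frac{1+|s'|^{1/2}}{|s|^{1/2}}\,ds\,ds'<\infty .
\end{align*}
Rounding changes the test function by $O(h/t)$ on a set that carries $O(t^{3/2})$
points on average. The resulting linear statistic has variance $O(h^2t^{-1/2})$.

(c) Consider the operators $(e^{isf}-1)\J_r$ and $(e^{isf}-1)\hA$ on $I_{(M+2)t}$, and
the operators $\sum(e^{isf(x)}-1)B'_x$ and $\sum(e^{isf(x)}-1)B_x$. For small $|s|$
all four have norm at most $\frac12$. For the middle two this uses the second bound of
Proposition~\ref{p41}. On the ball of radius $\frac12$, the function
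$\log\det(1+\cdot)$ is Lipschitz in the trace norm. The middle two determinants are
equal, so the other two bounds of Proposition~\ref{p41} give (c).
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{t3}]
By (c), $\Gamma(s)=is\mu+O(\tau s^2)$. By (a) and (b) we can fix a small real $s$ such
that $|\Gamma(s)|\ge c\tau$ and $|\E e^{isU}|\ge\frac12$. If $\tau$ is at most a small
constant $\tau_0$, this gives
$$
|\av{e^{isU}}^n-\E e^{isU}|\ge c\tau .
$$
Let $N=N_{(M+2)t}$. The observable $G=e^{isU}1_{N<k}$ is a function of the $k$ largest
points, and $|e^{isU}-G|\le2^{N-k}$. By \eqref{e42} and \eqref{e43} with $q\equiv2$,
replacing $e^{isU}$ by $G$ changes the difference above by at most
$C\tau2^{-k}e^{Ct^{3/2}}$. By Proposition~\ref{p23}, replacing $M^n$ by $M_n$ costs
$O(h^2t)=O(\tau t^{-3/2})$. Both errors are small compared with $\tau$ if $t_1$ is
large and $k\ge C_1t^{3/2}$ for a large constant $C_1$. Taking
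$$
t=\min\bigl((k/C_1)^{2/3},(\tau_0h^{-2})^{2/5}\bigr),
$$
we obtain $d(n,k)\ge c\min(1,h^2k^{5/3})$ for all $k$ above some constant $k_0$.

For $k\le k_0$ we use Theorem~\ref{t4}, whose proof is independent of this section.
The event $\la_1-1<l$ corresponds to the event $\zeta_1<h(l-2r)$, and $F_1\ne0$ because
$\int F_1=-\frac1{60}\int\xi^2dF<0$. Hence $d(n,k)\ge d(n,1)\ge ch^2$.

Finally, let $k/n^{1/5}\to\infty$, and choose $t$ so that $\tau=T$ is large. By (b) and
(c), the variance of $U$ under $M^n$ is $O(T)$. By \eqref{e42}, $N<k$ with probability
tending to one. By Chebyshev's inequality, the event $\{U>\E U+\mu/2,\ N<k\}$ has
probability $1-O(1/T)-o(1)$ under $M^n$, hence also under $M_n$. Under the rounded Airy
ensemble its probability is $O(1/T^2)$. Since $T$ is arbitrary, $d(n,k)\to1$.
\end{proof}

\section{Complete expansion for the first row}\label{s5}

\subsection{The poissonized distribution}
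Fix $m\ge1$, let $t=h^{-1/20}$, and suppose that $\xi=h(l-2r)$ satisfies $|\xi|\le t$.
Put $\rho=r+z/h$ with $|z|\le t^{-1/2}$. By \eqref{e21},
$$
B(\rho^2):=M^{\rho^2}(\la_1\le l)=\det(1-H^2),\qquad
H=\bigl[J_{l+1+j+j'}(2\rho)\bigr]_{j,j'\ge0}\,.
$$
We move the Hankel matrix $H$ to $L^2(0,\infty)$ by means of the real orthonormal basis
$(4/h)^{1/2}(-1)^jL_j(4a/h)e^{-2a/h}$, where $L_j$ are the Laguerre polynomials. By
their generating function, the vector $(e^{i(j+1/2)\varphi})_{j\ge0}$ becomes
$(dp/d\varphi)^{1/2}e^{ipa}$, where $p=\frac2h\tan\frac\varphi2$. Thus $H$ becomes the
integral operator with kernel
$$
\frac1{2\pi}\int e^{i\Psi}e^{ip(a+a')}\,dp,\qquad \Psi=l\varphi-2\rho\sin\varphi ,
$$
where $\varphi=u+i\eta$ and $|u|\le\pi$.

By \eqref{e26}, the part $|u|>ht$ has trace norm $O(\eta^{-1}e^{-ct})$, which is
smaller than any power of $h$. On the remaining part $|p|\le2t$ and
$p=\varphi/h+O(h^2t^3)$, so the kernel $e^{ip(a+a')}$ has trace norm at most $t$.
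Substituting $\varphi=2\arctan(hp/2)$ gives
$$
\Psi=\Psi_0+\sum_{j\ge1}h^{2j}\Psi_j,\qquad \Psi_0=(\xi-2z)p+\frac{p^3}3\,.
$$
Here $\Psi_j$ is a polynomial in $p,\xi,z$ of degree at most $2j+3$, and
$|\Psi_j|\le C^jt^{2j+3}$. Consequently
$$
e^{i\Psi}=e^{i\Psi_0}\sum_{j<m}h^{2j}\Pi_j+O\bigl((h^2t^5)^m\bigr),
$$
where $\Pi_j(p,\xi,z)$ is a polynomial of degree at most $5j$ and $\Pi_0=1$. The factor
$e^{i\Psi_0}$ is $O(e^{-ct})$ at the ends of the contour and has Gaussian decay on
their horizontal continuations, so we may extend the contour to infinity. We conclude
that, in trace norm,
\begin{equation}\label{e51}
H=\sum_{j<m}h^{2j}H_j(\xi,z)+O(h^m),\qquad
H_j(\xi,z)=\frac1{2\pi}\int e^{i\Psi_0}\,\Pi_j\,e^{ip(a+a')}\,dp ,
\end{equation}
the last integral being over any horizontal line in the upper half-plane.

The operators $H_j$ do not depend on $h$ and are entire in $\xi$ and $z$. Define
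$$
\cG(\xi,y,z)=\det\Bigl(1-\bigl(\textstyle\sum_{j<m}y^jH_j(\xi,z)\bigr)^2\Bigr),
$$
and let $G_{ji}(\xi)$ be the coefficient of $y^jz^i$ in $\cG$. For $j<m$ it does not
depend on $m$. Since $H_0$ has kernel $\Ai(\xi-2z+a+a')$, we have
$\cG(\xi,0,z)=F(\xi-2z)$.

\begin{lemma}\label{l51}
For any $t\ge2$ and real $|\xi_0|\le t$, we have $|\cG|\le C$ on the polydisc
$|\xi-\xi_0|,|y|,|z|\le t^{-7}$. The function $F'$ and all $G_{ji}$ other than
$G_{00}=F$ are Schwartz functions.
\end{lemma}

\begin{proof}
Integrating over the line $\operatorname{Im}p=1/t$ gives $\|H_j\|_1\le C_jt^{5j+2}$ for
$|\xi-\xi_0|,|z|\le t^{-1/2}$. With Cauchy's estimate for $H_0$, this shows that on the
polydisc $\sum y^jH_j$ is within trace distance $O(1)$ of $H_0(\xi_0,0)$.

The square of $H_0(\xi_0,0)$ is the Airy kernel on $(\xi_0,\infty)$, a nonnegative
contraction. Proposition~\ref{pA2} with $q=0$ therefore gives
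$$
|\cG|\le C\exp\Bigl(-\int_{\xi_0}^\infty\A(s,s)\,ds\Bigr).
$$
Take $t=2+|\xi_0|$. By Cauchy's estimates, each $G_{ji}$ and all its derivatives are
$O(e^{-c|\xi_0|^{3/2}})$ as $\xi_0\to-\infty$. As $\xi_0\to+\infty$, integrating over
$\operatorname{Im}p=1$ gives $\cG-1=O(e^{-\xi_0})$ on the unit polydisc, and we use
Cauchy's estimates again.
\end{proof}

\subsection{Proof of Theorem \ref{t4}}
Return to $t=h^{-1/20}$. By \eqref{e51} and Proposition~\ref{pA2},
$B(\rho^2)=\cG(\xi,h^2,z)+O(h^m)$ for $|z|\le t^{-7}$. Taylor's formula in $y$ and
Lemma~\ref{l51} then give, on the same disc,
\begin{equation}\label{e52}
B(\rho^2)=\sum_{j<m}h^{2j}\sum_{i\ge0}G_{ji}(\xi)z^i+O(h^m).
\end{equation}
Since $\theta=\rho^2=n(1+h^2z)^2$, we have
$\partial_\theta=h^4(2+2h^2z)^{-1}\partial_z$. Also $b_i(n)$ is a polynomial in
$n=h^{-6}$ of degree at most $i/2$. Differentiate \eqref{e52} by Cauchy's formula, and
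note that $ht^7\le1$. We see that for $i\ge1$ the term $b_i(n)B^{(i)}(n)$ is, up to
$O(h^m)$, a polynomial in $h^2$ divisible by $h^i$. Its coefficients are linear
combinations of the $G_{ji'}(\xi)$ with $i'\ge1$.

Now apply Proposition~\ref{p23} with $2m$ terms. Its error is $O(h^m)$. As $m$ is
arbitrary and the coefficients are bounded, we obtain \eqref{e12} for $|\xi|\le t$,
with Schwartz functions $F_j$. The estimate extends to $|\xi|>t$, because
$M_n(\la_1\le l)$ is monotone in $l$ and the functions $F'$, $F_j$ decay rapidly.

To find $F_1$ we use the poissonized correction term of Baik and Jenkins
\cite[Theorem~1.3]{BJ}, which in our notation reads
$G_{10}=-\frac1{10}F''-\frac1{60}\xi^2F'$. The only other contribution of order $h^2$
comes from $b_2(n)B''(n)=-\frac12h^2F''+O(h^4)$. Their sum is the stated formula.

It remains to treat the moments. Let $\mathcal F=F+\sum_{j\le m}h^{2j}F_j$, let $g$ be
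a polynomial, and put $V=h(\la_1-\frac12-2r)$. The row $\la_1$ takes only $n$ values,
so summing the error in \eqref{e12} against $g$ loses a fixed power of $n$. This is
absorbed by taking $m$ large. The Poisson summation formula then gives, up to an
arbitrarily high power of $h$,
$$
\av{g(V)}_n=\frac1h\int g(\xi)\bigl(\mathcal F(\xi+\tfrac h2)-\mathcal F(\xi-\tfrac h2)\bigr)d\xi
=\int\Bigl(\int_{-1/2}^{1/2}g(\xi+hu)\,du\Bigr)d\mathcal F(\xi).
$$
The right side is a polynomial in $h^2$. The choice $g(\xi)=\xi$ gives the expansion of
the mean. \qed

\appendix

\section{Total variation estimates for determinantal processes}

\subsection{Coefficients of a determinant}
Let $I$ be a finite set. We identify a complex measure on configurations in $I$,
possibly with multiple points, with its generating function
$P(g)=\sum_\nu P_\nu g^\nu$ in the variables $g=(g_x)_{x\in I}$. For $q\in[0,2]^I$ put
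$\|P\|_q=\sum|P_\nu|q^\nu$. This norm bounds the integral of any $q$-bounded
observable. When $q\equiv1$ we write $\|P\|$.

\begin{lemma}\label{lA1}
For any complex $m\times m$ matrices $C_0$ and $C_x$, $x\in I$,
$$
\Bigl\|\det\Bigl(C_0+\sum_xg_xC_x\Bigr)\Bigr\|_q
\le\exp\Bigl(\|C_0\|_1+\sum_xq_x\|C_x\|_1-m\Bigr).
$$
\end{lemma}

\begin{proof}
Replacing $C_x$ by $q_xC_x$, we may assume $q\equiv1$. Factor each matrix as
$C_j=U_jV_j^*$ with $\|U_j\|_2^2=\|V_j\|_2^2=\|C_j\|_1$. Let $U$ and $V$ be the block
rows formed by the $U_j$ and the $V_j$. By the Cauchy--Binet formula, the determinant
is a sum over $m$-element sets $T$ of columns, and the term of $T$ is a monomial times
$\det U_T\,\overline{\det V_T}$. By Cauchy--Schwarz and Cauchy--Binet, its norm is at
most $(\det UU^*\det VV^*)^{1/2}$. Finally, $\det A\le e^{\tr A-m}$ for $A\ge0$.
\end{proof}

\subsection{Perturbation of the kernel}
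For a matrix $K$ on $I$, and for a family $B=(B_x)_{x\in I}$ of trace class operators
on a Hilbert space, put
$$
P_K(g)=\det(1+(g-1)K),\qquad P_B(g)=\det\Bigl(1+\sum_x(g_x-1)B_x\Bigr).
$$
Thus $P_K$ is the measure with correlation kernel $K$. Set $\|B\|_1=\sum\|B_x\|_1$ and
$$
D_q(K)=\exp\sum_x(q_x-1)K(x,x),\qquad D_q(B)=\exp\sum_x(q_x-1)\tr B_x\,.
$$

\begin{proposition}\label{pA2}
Let $K$ be Hermitian with $0\le K\le1$, and let $\De$ be an arbitrary matrix. Then
$$
\|P_{K+\De}\|_q\le D_q(K)\,e^{5\|\De\|_1}.
$$
If $\|\De\|_1\le C_0$, then $\|P_{K+\De}-P_K\|_q\le CD_q(K)\|\De\|_1$, with $C$
depending only on $C_0$. The same two bounds hold for a family $B$ with $B_x\ge0$ and
$\sum B_x\le1$, perturbed by an arbitrary trace class family $\De=(\De_x)$.
\end{proposition}

For Hermitian $K+\De$ between $0$ and $1$, a Lipschitz bound of this type also follows
from the trace distance estimates for free fermion states in \cite{BMEL}. We need
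complex perturbations, and the weights.

\begin{proof}
Let $N=|I|$, $R=K^{1/2}$, and $\De=UV^*$ with $\|U\|_2^2=\|V\|_2^2=\|\De\|_1$. Then
$K+\De=A'A$, where $A=\left[\begin{smallmatrix}R\\V^*\end{smallmatrix}\right]$ and
$A'=[R\;\;U]$. So
$$
P_{K+\De}(g)=\det\Bigl(1-AA'+\sum_xg_x\,Ae_xe_x^*A'\Bigr),
$$
a determinant of size $2N$. We have
$\|Ae_xe_x^*A'\|_1\le K(x,x)+\frac12(|U^*e_x|^2+|V^*e_x|^2)$ and
$$
1-AA'=\begin{bmatrix}-RU\\1\end{bmatrix}\begin{bmatrix}-V^*R&1\end{bmatrix}
+\begin{bmatrix}1-K-R\De R&0\\0&-V^*U\end{bmatrix}.
$$
The last formula gives $\|1-AA'\|_1\le2N-\tr K+3\|\De\|_1$. Now Lemma~\ref{lA1} yields
the first bound.

For a family on a finite-dimensional space, apply Lemma~\ref{lA1} directly with
$C_x=B_x+\De_x$ and $C_0=1-\sum C_x$. In general, compress to finite-dimensional
subspaces and use Fatou's lemma.

In both cases the second bound follows from the first by the Schwarz lemma, applied to
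$z\mapsto P_{K+z\De}-P_K$ on the disc $|z|\le C_0/\|\De\|_1$.
\end{proof}

\begin{corollary}\label{cA3}
Let $0\le K\le1$ and $0<\ep\le1\le\Lambda$. Suppose $\De=\De_0+\De_1$, where $\De_0$
has rank at most $p$, $\|\De_0\|_1\le\ep\Lambda$ and $\|\De_1\|_1\le\ep$. Then
$\|P_{K+\De}-P_K\|\le C\ep\Lambda^p$, with an absolute constant $C$.
\end{corollary}

\begin{proof}
Let $|z|\le1/\ep$. The function $y\mapsto P_{K+z\De_1+yz\De_0}$ is a polynomial of
degree at most $p$, and its norm is at most $e^{10}$ for $|y|\le1/\Lambda$. By the
maximum principle outside this disc, its norm at $y=1$ is at most $e^{10}\Lambda^p$.
Now apply the Schwarz lemma in $z$.
\end{proof}

\subsection{Decay of characteristic functions}

\begin{proposition}\label{pA4}
Let $\omega$ be a determinantal process on a finite set $\mathfrak X$ with Hermitian
kernel $0\le K\le1$. Let $G$ be a $q$-bounded observable on $I\subset\mathfrak X$, and
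let $|u_x|=1$ for $x\in\mathfrak X$. Then
$$
\Bigl|\E\Bigl[G\prod_{x\in\omega}u_x\Bigr]\Bigr|\le D_q([K]_I)\,
\exp\Bigl(-\frac18\sum_{x,y\notin I}|u_x-u_y|^2|K(x,y)|^2\Bigr).
$$
\end{proposition}

\begin{proof}
Absorb the factors $u_x$ with $x\in I$ into $G$. Let $R=K^{1/2}$, let $W$ consist of
the rows of $R$ indexed by $\mathfrak X\setminus I$, and let $u$ also denote the
diagonal matrix $(u_x)_{x\notin I}$. Then
$$
\E\prod_{x\in\omega\cap I}g_x\prod_{x\in\omega\setminus I}u_x
=\det\Bigl(1-K+W^*uW+\sum_{x\in I}g_x\,Re_xe_x^*R\Bigr).
$$
By Lemma~\ref{lA1}, the $q$-norm of this polynomial is at most
$D_q([K]_I)e^{-\gamma}$, where $\gamma=\tr W^*W-\|W^*uW\|_1$.

We bound $\gamma$ by the variational formula familiar from the Bures distance. Choose a
unitary $O$ with $\tr(W^*uWO)=\|W^*uW\|_1$, and put $V=uWO$. Then
$\gamma=\frac12\|W-V\|_2^2$. Since $\|W\|,\|V\|\le1$, we have
$\|WW^*-VV^*\|_2\le2\|W-V\|_2$. The entries of $WW^*-VV^*$ are
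$(1-u_x\bar u_y)K(x,y)$ for $x,y\notin I$, and the claim follows.
\end{proof}

\end{document}
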